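\documentclass[11pt]{amsart}
\usepackage{amssymb,bm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{hypothesis}{Hypothesis}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}

\DeclareMathOperator{\STD}{STD}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}

\title[Euler flows with noisy data]{Loss of smoothness in two-dimensional Euler flows with noisy data}
\author{Claude}
\date{Autonomous unpublished manuscript}

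\begin{document}

\begin{abstract}
Yudovich conjectured that a typical two-dimensional ideal flow loses smoothness in infinite time. We prove this on the torus, in the sense of measure and with a rate. Let $X$ be $C^r$, $r>0$, or $H^r$, $r>2$. If we add arbitrarily small sampled noise to any initial vorticity in $X$, then almost surely the $X$ norm of the vorticity reaches $T^{r/3-o(1)}$ by time $T$. For non-integer $r$, the $C^r$ norm tends to infinity for an open and dense set of data. We show first that every flow with non-zero H\"older continuous vorticity stretches the fluid without bound. Then we use a single realization of the noise to detect that stretching.
\end{abstract}
\maketitle

\section{Introduction}
This paper is about the long time behavior of typical solutions of the Euler equation
\begin{equation}\label{euler}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=(-\partial_2,\partial_1)\Delta^{-1}\omega,\qquad \omega|_{t=0}=\omega_0
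\end{equation}
on $\T^2=\R^2/\Z^2$, where $\omega_0$ has zero mean. The solution is $\omega(t)=\omega_0\circ\Phi_t^{-1}$, with $\Phi_t$ the area preserving flow of $u$, and it keeps the H\"older or the Sobolev regularity of $\omega_0$ at every finite time. Yudovich \cite{Y74,Y00} conjectured that this regularity deteriorates as $t\to\infty$: the vorticity gradient should be unbounded for a substantial set of data, containing in particular small perturbations of every steady flow. We refer to \cite{MSY,DE} for a discussion.

We prove the conjecture on $\T^2$ with ``substantial'' meaning ``almost every''. Let $X$ be $C^r$, $r>0$, or $H^r$, $r>2$. We construct a random function $W$, as small in $X$ as we wish, such that for \emph{every} $f\in X$, the solution with $\omega_0=f+W$ satisfies
\begin{equation}\label{main}
\liminf_{T\to\infty}\frac{\log M(T)}{\log T}\ge\frac r3,\qquad M(T):=\sup_{0\le t\le T}\|\omega(t)\|_X,
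\end{equation}
almost surely, see Theorem~\ref{thm_main} and Corollary~\ref{cor_Y}. The case $X=C^1$ is that of the vorticity gradient. There is no symmetry assumption, and $f$ need not be close to a steady state. Some data must be excluded, as the following example shows.

\begin{example}\label{ex1}
Let $u=(U(x_2),0)$ be a non-zero shear flow. Then $\omega=-U'$ does not depend on $t$, although the differential of $\Phi_t(a)=(a_1+tU(a_2),a_2)$ grows linearly. The fluid is stretched along the level curves of the vorticity, and the vorticity does not register that.
\end{example}

The idea behind our choice of $W$ comes from the work of Stefanov and Tindel \cite{ST} on noise in inverse problems. They show that a \emph{single} realization of white noise, sampled with step $h$ and interpolated, has a deterministic power spectrum in phase space as $h\to0$. That spectrum charges all points and all directions, and a Fourier Integral Operator (FIO) moves it by its canonical transformation. Now, $g\mapsto g\circ\Phi_t^{-1}$ is an FIO with the canonical transformation $(a,\xi)\mapsto(\Phi_t(a),D\Phi_t(a)^{-T}\xi)$. It should therefore move a fixed portion of the noise near $a$ from frequency $1/h$ to frequency $|D\Phi_t(a)|/h$, whatever the direction of the stretching is. We need three new ingredients to turn this into a proof.

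The first one is that stretching always takes place. If $\theta(t,a)$ is the angle through which the fluid particle $a$ has turned by time $t$, we show that
\begin{equation}\label{lyap}
\frac{\mathrm{d}}{\mathrm{d}t}\int\omega_0\,\theta\dd a\ \ge\ \frac14\int\frac{\omega_0^2}{|D\Phi_t|^2}\dd a .
\end{equation}
Particles cannot turn much unless the fluid is strained. This leads to Theorem~\ref{thm_stretch}: for \emph{every} H\"older continuous $\omega_0\ne0$, we have $\|D\Phi_t\|_{L^\infty}\to\infty$, essentially at least as fast as $t^{1/3}$.

The second one deals with the fact that our FIO depends on the noise, in a way we cannot follow for a long time. In Theorem~\ref{thm_noise}, we bound the spatial variance of one realization from below along all short polynomial curves at once. This is enough because $\Phi_t$ is almost one derivative smoother than $\omega_0$.

The third one is quantitative. We do not take the limit $h\to0$ for a fixed $t$; we take $h$ to be a negative power of the stretching. This allows the noise to be smoother than the norm which grows, and it covers Gaussian data with a power law spectrum, see Corollary~\ref{cor_G}. If the noise is exactly as rough as the norm permits, we get more: for non-integer $r$, we have $\|\omega(t)\|_{C^r}\to\infty$ on an open dense subset of $C^r$, see Theorem~\ref{thm_open}.

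There is a large literature on growth for \eqref{euler}, and we mention only the works closest to ours. Much faster growth is known for special data \cite{Den,KS,Zl,JYZ}. Koch \cite{Koch} and Morgulis, Shnirelman and Yudovich \cite{MSY} converted the stretching of a given flow into instability in H\"older norms. Drivas, Elgindi and Jeong \cite{DEJ} proved Baire generic growth near stable steady states. Shnirelman \cite{Sh} found a microlocal Lyapunov function for data of limited smoothness, and Said \cite{Said} proved for such data that a high, data dependent norm of $\Phi_t$ grows at least like $t^{1/3}$. Theorem~\ref{thm_stretch} concerns the first derivatives of $\Phi_t$, and it includes smooth data. The strongest global result we know of is due to Alazard and Said \cite{AS}, who proved loss of regularity in infinite time for a dense $G_\delta$ set of data. A dense $G_\delta$ set can have measure zero and empty interior. We are not aware of an earlier result for almost all data or for an open dense set of them, nor of an earlier appearance of \eqref{lyap}. Other ideas we borrow are credited where they are used.

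Section~\ref{sec_pre} contains notation and a local expansion of the flow. We prove \eqref{lyap} and its consequences in section~\ref{sec_rot}. The noise is studied in section~\ref{sec_noise}, and \eqref{main} is proved in section~\ref{sec_Y}. Section~\ref{sec_open} treats noise of critical size.

\section{Preliminaries on the Euler flow}\label{sec_pre}
\subsection{Notation and basic facts}
Functions on $\T^2$ are viewed as periodic functions on $\R^2$, and $\Phi_t$ is lifted to $\R^2$, so that $\Phi_t(a)-a$ is periodic. We write $|A|$ for the measure of a set or for the operator norm of a matrix. If $A$ is a $2\times 2$ matrix with $\det A=1$, then $|A^{-1}|=|A|\ge1$.

Throughout, $X$ is the space of the real functions with zero mean in one of the spaces
\[
C^r(\T^2),\quad r>0,\qquad\text{or}\qquad H^r(\T^2),\quad r>2.
\]
For integer $r$, $C^r$ has its classical meaning. We fix a non-integer $\rho$ with $\max(r,1)<\rho<r+1$, and set
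\begin{equation}\label{par}
d=\lfloor\rho\rfloor,\qquad m=\lfloor r\rfloor+1,\qquad \alpha_0=\min(r,1),\qquad \delta_0=(\alpha_0\rho-r)/2>0.
\end{equation}
Functions in $X$ are H\"older continuous with exponent $\alpha_0$.

We use the classical well-posedness theory, see, e.g., \cite{MB,MP}. For $\omega_0\in X$, there is a unique global solution, bounded in $X$ on finite time intervals, and $u$ is continuous in $t$ with values in $C^1$. We have
\begin{equation}\label{ubounds}
\|u(t)\|_{L^\infty}\le C\|\omega_0\|_{L^\infty},\qquad \|Du(t)\|_{L^\infty}\le C\|\omega(t)\|_X .
\end{equation}
If $\omega_0\in C^r$ with $r$ not an integer, then $\Phi_t^{\pm1}\in C^{r+1}$. Convergence of the data in $X$ implies uniform convergence of $\omega(t)$ for each $t$. Therefore, $M(T)$ is a lower semicontinuous function of $\omega_0\in X$.

\subsection{Taylor expansion of the velocity}
\begin{lemma}\label{lem_N}
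There is a measurable $N(t,x)\ge0$ with $\|N(t,\cdot)\|_{L^2}\le C\|\omega(t)\|_X$ such that whenever $N(t,x)<\infty$, we have
\[
|u(t,x+y)-P_{t,x}(y)|\le N(t,x)|y|^\rho,\qquad |y|\le1,
\]
with a polynomial $P_{t,x}$ of degree at most $d$, whose coefficients are measurable in $(t,x)$ and bounded by $N(t,x)$.
\end{lemma}

\begin{proof}
If $X=C^r$, then $\|u\|_{C^\rho}\le C\|\omega\|_X$ by the Schauder estimates, and we take $N=C\|\omega(t)\|_X$. Let $X=H^r$, and let $u=\sum_{j\ge0}u_j$ be a Littlewood--Paley decomposition. Let $U_j$ be the convolution of $|u_j|$ with $2^{2j}(1+2^j|\cdot|)^{-\rho}$. Since $\rho>2$, we have $\|U_j\|_{L^2}\le C\|u_j\|_{L^2}$. Each $u_j$ is reproduced by convolution with a rescaled Schwartz function, hence
\[
|\partial^\gamma u_j(x+y)|\le C_\gamma2^{j|\gamma|}(1+2^j|y|)^\rho\,U_j(x).
\]
Considering the cases $2^j|y|\le1$ and $2^j|y|>1$ separately, we see that $u_j(x+y)$ differs from its Taylor polynomial of degree $d$ at $x$ by at most $C(2^j|y|)^\rho U_j(x)$. We sum over $j$ and take $N=C\sum_j2^{j\rho}U_j$. Since $\rho<r+1$, we get $\|N\|_{L^2}\le C\|u\|_{H^{r+1}}$.
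\end{proof}

\subsection{Taylor expansion of the flow}
\begin{definition}\label{def_reg}
Let $\Lambda\ge2$. We call $a$ $\Lambda$-regular on $[0,T]$ if
\[
\sup_{0\le t\le T}|D\Phi_t(a)|\le\Lambda,\qquad \int_0^TN(t,\Phi_t(a))\dd t\le\Lambda .
\]
\end{definition}

The point of the next lemma is that its constants are polynomial in $\Lambda$. Gronwall's inequality would give exponential ones.

\begin{lemma}\label{lem_jet}
There is $C_1=C_1(\rho)\ge1$ with the following property. Let $a$ be $\Lambda$-regular on $[0,T]$, let $t,t'\in[0,T]$, and set $\Psi=\Phi_{t'}\circ\Phi_t^{-1}$, $x=\Phi_t(a)$. Then there is a polynomial map $Q$ of degree at most $d$, with $Q(0)=0$, $DQ(0)=D\Psi(x)$, and with coefficients bounded by $\Lambda^{C_1}$, so that
\[
|\Psi(x+y)-\Psi(x)-Q(y)|\le\Lambda^{C_1}|y|^\rho\qquad\text{for }|y|\le\Lambda^{-C_1}.
\]
\end{lemma}

\begin{proof}
Write $N(s)=N(s,\Phi_s(a))$ and $Y(s)=\Phi_s(\Phi_t^{-1}(x+y))-\Phi_s(a)$. As long as $|Y|\le1$, Lemma~\ref{lem_N} gives
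\[
\dot Y=Du(s,\Phi_s(a))Y+\tilde P_s(Y)+E(s),\qquad Y(t)=y,\qquad |E(s)|\le N(s)|Y|^\rho,
\]
where $\tilde P_s$ consists of the terms of $P_{s,\Phi_s(a)}$ of degree at least two. Let $Z$ solve the same problem with $E=0$; in that problem we allow $y\in\mathbf{C}^2$.

The propagator of the linear part is $D\Phi_s(a)D\Phi_{s'}(a)^{-1}$, and its norm is at most $\Lambda^2$. The other terms are bounded by $CN(s)|Y|^{1+\nu}$, where $\nu=\min(\rho-1,1)$, and similarly for $Z$. Choose $r_0=\Lambda^{-C'}$, $C'=C'(\rho)$, so that $\Lambda^3(2\Lambda^2r_0)^\nu$ is less than a sufficiently small constant. Duhamel's formula and a continuity argument show that for $|y|\le r_0$, we have $|Y|,|Z|\le2\Lambda^2|y|\le1$ on $[0,T]$. Subtracting the two Duhamel formulas, we get
\[
\sup|Y-Z|\le\tfrac12\sup|Y-Z|+\Lambda^3(2\Lambda^2|y|)^\rho .
\]
The map $y\mapsto Z(t')$ is holomorphic and bounded by $1$ in the complex ball $|y|<r_0$. We take $Q$ to be its Taylor polynomial of degree $d$ and apply the Cauchy estimates. Constants are absorbed into powers of $\Lambda\ge2$.
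\end{proof}

\section{Rotation and stretching}\label{sec_rot}
There is no noise in this section. We fix $0\neq\omega_0\in C^\alpha(\T^2)$, $0<\alpha<1$, with zero mean, and allow the constants to depend on it. Set $L(t)=\|D\Phi_t\|_{L^\infty}$.

\subsection{A Lyapunov function}
Identify $\R^2$ with $\mathbf{C}$, and let $\partial=(\partial_1-\ii\partial_2)/2$, $\bar\partial=(\partial_1+\ii\partial_2)/2$. Set $p=\partial\Phi_t$, $q=\bar\partial\Phi_t$. Then
\[
D\Phi_t\,v=pv+q\bar v,\qquad |p|^2-|q|^2=1,\qquad |D\Phi_t|=|p|+|q| .
\]
In particular, $|p|\ge1$. Let $\theta(t,a)$ be the continuous branch of $\arg p$ with $\theta(0,a)=0$. It is periodic in $a$, and it is the angle in the polar decomposition of $D\Phi_t(a)$. The integral of such an angle goes back to Ruelle \cite{Ru}. We weight it by the vorticity.

\begin{proposition}\label{pr_lyap}
Inequality \eqref{lyap} holds. Moreover, for every measurable $G\subset\T^2$ and every $T>0$,
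\begin{equation}\label{lyap2}
c\int_0^T\frac{\mathrm{d}t}{\|D\Phi_t\|_{L^1}^2}\le\int_G\omega_0(a)\,\theta(T,a)\dd a+CT\,|\T^2\setminus G| .
\end{equation}
\end{proposition}

\begin{proof}
Since $u=u_1+\ii u_2$ is divergence free, $\partial u=\ii\omega/2$. Set $S=2(\bar\partial u)\circ\Phi_t$. By Parseval's identity and the conservation of area,
\begin{equation}\label{S}
\|S\|_{L^2}=2\|\bar\partial u\|_{L^2}=2\|\partial u\|_{L^2}=\|\omega_0\|_{L^2}.
\end{equation}
Apply $\partial$ to $\dot\Phi_t=u\circ\Phi_t$ to get $2\dot p=\ii\omega_0p+S\bar q$. Thus $2\dot\theta=\omega_0+\Im(S\bar q/p)$, and
\[
4\omega_0\dot\theta\ \ge\ 2\omega_0^2-\omega_0^2\frac{|q|^2}{|p|^2}-|S|^2\ =\ \frac{\omega_0^2}{|p|^2}+\omega_0^2-|S|^2 .
\]
Integrating over $G$ and using \eqref{S} and $|p|\ge1$, we obtain
\[
4\frac{\mathrm{d}}{\mathrm{d}t}\int_G\omega_0\theta\dd a\ge\int_{\T^2}\frac{\omega_0^2}{|p|^2}\dd a-2\int_{\T^2\setminus G}\omega_0^2\dd a .
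\]
For $G=\T^2$, this implies \eqref{lyap}. By Jensen's inequality for the probability measure proportional to $\omega_0^2\dd a$, the first integral on the right is at least $c\|p\|_{L^1}^{-2}$. This proves \eqref{lyap2}.
\end{proof}

In Example~\ref{ex1}, we have $p=1+\ii t\omega_0/2$ and $\omega_0\dot\theta=\omega_0^2/(2|p|^2)$. So the power of $|D\Phi_t|$ in \eqref{lyap} cannot be lowered.

\subsection{Rotation requires strain}
The principle in the title is due to John \cite{John}. We need two versions of it. The first one adapts to the torus the holomorphic motion argument of Astala, Iwaniec, Prause and Saksman \cite{AIPS}.

We use the following classical facts, see \cite[Chapters 5 and 15]{AIM}. If $\mu\in C^\alpha(\mathbf{C})$ and $\sup|\mu|<1$, then $\bar\partial F=\mu\,\partial F$ has a solution which is a quasiconformal homeomorphism of $\mathbf{C}$. It is unique up to composition on the left with a complex affine map, its Jacobian is positive everywhere, and it satisfies the interior $C^{1+\alpha}$ Schauder estimates.

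\begin{lemma}\label{lem_qc}
For every $t$, we have $\big|\int\omega_0\,\theta(t,\cdot)\dd a\big|\le CL(t)\log(2L(t))$.
\end{lemma}

\begin{proof}
Fix $t$, and write $L=L(t)$, $\mu=q/p$, $R=1+L^{-2}$. Then $|\mu|\le(L^2-1)/(L^2+1)$, so $|\zeta\mu|\le1-L^{-2}$ for complex $|\zeta|\le R$. Let $\mathcal B$ be the Fourier multiplier on $\T^2$ with $\mathcal B\bar\partial=\partial$ and $\mathcal B1=0$. Its norm on $L^2$ is one. Therefore,
\[
p_\zeta:=(\mathrm{Id}-\zeta\mathcal B\mu)^{-1}1,\qquad |\zeta|\le R,
\]
is holomorphic with values in $L^2(\T^2)$, and its norm there is at most $L^2$. We have $p_0=1$. Also, $p_1=p$, because $\Phi_t(a)-a$ is periodic and hence $p=1+\mathcal Bq$.

We claim that $p_\zeta$ has no zeros. Let $F$ be a homeomorphic solution of $\bar\partial F=\zeta\mu\,\partial F$. For $0\ne k\in\Z^2$, $F(\cdot+k)$ is another one. Thus it is $F$ followed by a complex affine map without fixed points, that is, by a translation. So $F(z)-bz-b'\bar z$ is periodic for some $b$, $b'$. The mean of the Jacobian of $F$ is $|b|^2-|b'|^2$, hence $b\neq0$. Then $\partial F/b=1+\mathcal B(\zeta\mu\,\partial F/b)$, which shows that $p_\zeta=\partial F/b\ne0$.

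By the Schauder estimates for $F/b$, the family $p_\zeta$ is bounded in $C^\alpha$. Hence $p_\zeta(a)$ is jointly continuous, and holomorphic in $\zeta$. Let $g_\zeta$ be its continuous logarithm with $g_0=0$. The function $\Im g_1-\theta(t,\cdot)$ is continuous with values in $2\pi\Z$, so it is a constant.

Let $w=1\pm\omega_0/\|\omega_0\|_{L^\infty}$, which is a probability density bounded by $2$, and set $H(\zeta)=\int wg_\zeta\dd a$. By Jensen's inequality, $\Re H<A:=\log(4L^2)$. We also have $H(0)=0$, and $\Re H(1)\ge0$ since $|p|\ge1$. The Schwarz lemma applied to $H/(2A-H)$ yields
\[
R^2|H(1)|^2\le|2A-H(1)|^2\le4A^2+|H(1)|^2 .
\]
Thus $|H(1)|\le\sqrt2AL$. It remains to subtract the values of $\Im H(1)$ for the two choices of $w$, and to use $\int\omega_0\dd a=0$.
\end{proof}

The second version needs only the $L^1$ norm of $D\Phi_T$, but it is limited to regular points. It uses the conservation of area to average winding numbers, as in \cite{GL}.

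\begin{lemma}\label{lem_wind}
Assume also that $\omega_0\in X$. Let $\Lambda\ge T\ge2$, and let $G\subset\T^2$ be the set of the points which are $\Lambda$-regular on $[0,T]$. Then
\[
\int_G|\theta(T,a)|\dd a\le C\|D\Phi_T\|_{L^1}\log\Lambda .
\]
\end{lemma}

\begin{proof}
For $v\ne0$, set $z_v(t,a)=(\Phi_t(a+v)-\Phi_t(a))/v$, a non-zero complex number. Let $\theta_v(t,a)$ be its continuous argument vanishing at $t=0$, and let $\Theta_s(a)$ be the mean of $\theta_v(T,a)$ over the circle $|v|=s$.

By \eqref{ubounds}, there is $s_1=CT\ge1$ so that $|z_v-1|\le1/2$ for $|v|=s_1$ and $t\le T$. Hence $|\Theta_{s_1}|\le\pi/2$. By Lemma~\ref{lem_jet}, there is $s_0=\Lambda^{-C}$ so that for $a\in G$, $|v|=s_0$ and $t\le T$,
\[
|z_v-p-q\bar v/v|<\Lambda^{-1}\le|p|-|q| .
\]
Then $\Re(z_v/p)>0$ for all $t\le T$. Therefore, $|\Theta_{s_0}-\theta(T,\cdot)|\le\pi/2$ on $G$.

Differentiate $\theta_v$ with respect to $|v|$, and then change the variable $a$ to $b=a+v$, to get
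\[
\int_{\T^2}|\Theta_{s_1}-\Theta_{s_0}|\dd a\le\frac1{2\pi}\int_{\T^2}|D\Phi_T(b)|\int_{s_0<|v|<s_1}\frac{\mathrm{d}v}{|v|\,|\Phi_T(b)-\Phi_T(b-v)|}\dd b .
\]
The map $v\mapsto\Phi_T(b)-\Phi_T(b-v)$ preserves area, and the integral of $1/|z|$ over a set of area at most $\pi s^2$ is at most $2\pi s$. So each shell $s/2<|v|\le s$ contributes at most $4\pi$ to the inner integral. There are $O(\log\Lambda)$ such shells.
\end{proof}

\subsection{Every flow stretches}
\begin{theorem}\label{thm_stretch}
Let $0\ne\omega_0\in C^\alpha(\T^2)$ have zero mean. Then $\|D\Phi_t\|_{L^\infty}\to\infty$ as $t\to\infty$, and
\begin{equation}\label{occ}
\big|\{t\ge0;\ \|D\Phi_t\|_{L^\infty}\le R\}\big|\le CR^3\log R,\qquad R\ge2 .
\end{equation}
\end{theorem}

\begin{proof}
Call that set $E_R$, and let $T\in E_R$. By \eqref{lyap2} with $G=\T^2$ and Lemma~\ref{lem_qc},
\[
R^{-2}|E_R\cap[0,T]|\le CR\log R .
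\]
This proves \eqref{occ}. Next, $\|Du(t)\|_{L^\infty}\le C\|\omega_0\circ\Phi_t^{-1}\|_{C^\alpha}\le CL(t)$. Hence $L(t')\le L(t)+C\int_t^{t'}L(s)^2\dd s$ for $t'>t$, and $t\in E_R$ implies $[t,t+c/R]\subset E_{2R}$. Since $|E_{2R}|<\infty$, the set $E_R$ is bounded.
\end{proof}

\section{Noise and its spatial variance}\label{sec_noise}
\subsection{Sampled white noise}
Fix a real $\chi\in C_0^\infty(\R^2)$, supported in the unit disk, equal to $1$ on $[-1/2,1/2]^2$, and with $\int\chi=0$. For $j\ge3$, we always write $h=2^{-j}$. Following \cite{ST}, we turn numbers $\bm w_{j,k}$ on a grid with step $h$ into a function by
\[
W_j(x)=\sum_{k\in\Z^2}\bm w_{j,k}\,\chi(x/h-k),
\]
where $\bm w_{j,k}$ depends on $k$ modulo $2^j\Z^2$ only. Then $W_j$ is periodic, it has zero mean, and
\begin{equation}\label{Wj}
\|W_j\|_{C^s}+\|W_j\|_{H^s}\le C_s2^{js}\max_k|\bm w_{j,k}|,\qquad s\ge0 .
\end{equation}
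We add such noise at all scales. Similar series are used in \cite{FJ} to study the regularity of typical functions.

\begin{hypothesis}\label{hyp}
The $\bm w_{j,k}$, $j\ge3$, $k\in\Z^2/2^j\Z^2$, are independent, and are either all symmetric random signs or all standard Gaussians. The initial vorticity is
\[
\omega_0=f+\sum_{j\ge3}\eps_jW_j,\qquad \eps_j\ge c\,2^{-j(r+\delta)},
\]
where $f\in X$ and the $\eps_j$ are deterministic, $c>0$, and $0\le\delta\le\delta_0$. Almost surely, the series converges uniformly and its sum is in $X$.
\end{hypothesis}

\subsection{The variance of the noise along curves}
For a function $g$ and a sequence of points $y=(y_i)$, $0\le i<(m+1)j^2$, we define $\STD_j(g;y)\geq0$ by
\begin{equation}\label{STD}
\STD_j(g;y)^2=\frac1{j^2}\sum_{b=0}^{j^2-1}\Big|\sum_{l=0}^m(-1)^l\binom ml g\big(y_{(m+1)b+l}\big)\Big|^2 .
\end{equation}
This is the spatial variance of $g$ along $y$ after a high-pass filter. If each value $g(y_i)$ changes by at most $\eta$, then $\STD_j$ changes by at most $2^m\eta$.

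\begin{definition}
We call $y$ a $j$-chain if $3h\le|y_i-y_{i'}|\le1/4$ for $i\ne i'$, and $y_i=\Gamma(i)$ for some polynomial curve $\Gamma:\R\to\R^2$ of degree at most $d$ with coefficients of modulus at most $2$.
\end{definition}

The next theorem replaces \cite[Theorem~4.1]{ST} in our setting. It gives only a lower bound, but the chain may depend on the noise.

\begin{theorem}\label{thm_noise}
Assume Hypothesis~\ref{hyp}. Almost surely, there is $j_0$ such that
\[
\STD_j(\omega_0;y)\ge\eps_j/5\qquad\text{for all $j\ge j_0$ and all $j$-chains $y$}.
\]
\end{theorem}

\begin{proof}
\textit{Step 1: A fixed chain.} For each $b$, choose $k_b\in\Z^2$ with $y_{(m+1)b}/h-k_b\in[-1/2,1/2]^2$. By the definition of a chain, the periodization of $\chi(\cdot/h-k_b)$ equals $1$ at $y_{(m+1)b}$ and vanishes at all other points of $y$. In particular, the $k_b$ are distinct modulo $2^j\Z^2$.

Condition on all the random variables except the $\bm w_{j,k_b}$. Then the $b$-th inner sum in \eqref{STD} is $\eps_j\bm w_{j,k_b}$ plus a constant. Those sums are independent, and each one has modulus at least $\eps_j/2$ with probability at least $1/2$. If this happens for a quarter of them, then $\STD_j\ge\eps_j/4$. By Hoeffding's inequality,
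\[
\mathbb P\big(\STD_j(\omega_0;y)<\eps_j/4\big)\le e^{-j^2/8}.
\]

\smallskip\noindent
\textit{Step 2: All chains.} Fix $K>(r+\delta_0)/\alpha_0$. The coefficients of the $j$-chains form a subset of a fixed ball in $\R^{2d+2}$. Take a maximal $2^{-Kj}$-separated subset of it; it has at most $2^{Cj}$ elements. By Step~1 and the Borel--Cantelli lemma, almost surely, for all large $j$, all chains in this net satisfy $\STD_j\ge\eps_j/4$.

The points of any other $j$-chain are within $Cj^{2d}2^{-Kj}$ of the points of a chain in the net. Since $\omega_0$ is H\"older continuous with exponent $\alpha_0$, the two values of $\STD_j$ differ by $o(\eps_j)$, uniformly over the chains.
\end{proof}

\subsection{The noise under the flow}
We show now that the noise detects the stretching. Set $\kappa=0$ if $X=C^r$, and $\kappa=1/2$ if $X=H^r$.

\begin{proposition}\label{pr_transfer}
There is $C_2=C_2(r,\rho)$ such that under Hypothesis~\ref{hyp}, almost surely, there exist $c>0$ and $\Lambda_0$ with the following property. Let $\Lambda\ge\Lambda_0$, $0\le t\le T$, $\lambda\ge1$. Let $A\subset\T^2$ be a set of positive measure consisting of points which are $\Lambda$-regular on $[0,T]$ and satisfy $|D\Phi_t(a)|\ge\lambda$. Then
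\begin{equation}\label{transfer}
\|\omega(t)\|_X\ge c\,\lambda^r\Lambda^{-C_2\delta}|A|^\kappa .
\end{equation}
\end{proposition}

\begin{proof}
Fix a realization for which Theorem~\ref{thm_noise} holds. Set $C_2=2C_1(1+1/\delta_0)$, and choose $j$ with $\Lambda^{-C_2}/2<h\le\Lambda^{-C_2}$. Then
\begin{equation}\label{hL}
\Lambda\le\Lambda^{C_1}\le\min\big(h^{-1/2},h^{-\delta_0/2}\big).
\end{equation}
For one of the two coordinate vectors $e$, the set $A'$ of those $a\in A$ for which $|D\Phi_t(a)^{-1}e|\ge\lambda/2$ has measure at least $|A|/2$. Set $\tau=8h/\lambda$.

Let $a\in A'$, represented in $[0,1)^2$, and let $x=\Phi_t(a)$. Take $Q$ from Lemma~\ref{lem_jet} with $t'=0$, and set $\Gamma(s)=a+Q(s\tau e)$. Then $4h\le|\Gamma'(0)|\le8\Lambda h$. For $0\le s\le(m+1)j^2$ and large $\Lambda$, \eqref{hL} implies
\[
s\tau\le\Lambda^{-C_1},\qquad |\Gamma'(s)-\Gamma'(0)|\le C\Lambda^{C_1}j^2h^2\le h .
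\]
It follows that $y_i=\Gamma(i)$ is a $j$-chain. Next, by Lemma~\ref{lem_jet}, \eqref{par} and \eqref{hL},
\[
|\omega(t,x+i\tau e)-\omega_0(y_i)|\le C\big(\Lambda^{C_1}(j^2h)^\rho\big)^{\alpha_0}=o(h^{r+\delta_0})=o(\eps_j),
\]
uniformly in $a$, $t$, $T$, $\lambda$. Therefore, by Theorem~\ref{thm_noise}, for $\Lambda\ge\Lambda_0$,
\begin{equation}\label{low}
\STD_j\big(\omega(t);(x+i\tau e)_i\big)\ge\eps_j/6,\qquad x\in\Phi_t(A').
\end{equation}

Up to a sign, the inner sums in \eqref{low} are values of the $m$-th finite difference $\Delta^m_{\tau e}\omega(t)$. Since $m>r$, we have
\[
\|\Delta^m_{\tau e}g\|_{L^\infty}\le C\tau^r\|g\|_{C^r},\qquad \|\Delta^m_{\tau e}g\|_{L^2}\le C\tau^r\|g\|_{H^r}.
\]
If $X=C^r$, we use \eqref{low} at one point. If $X=H^r$, we note that the integral over $x\in\T^2$ of the square of its left-hand side equals $\|\Delta^m_{\tau e}\omega(t)\|_{L^2}^2$. In both cases, $\eps_j|A|^\kappa\le C\tau^r\|\omega(t)\|_X$, which implies \eqref{transfer}.
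\end{proof}

\section{Back to Yudovich's conjecture}\label{sec_Y}
\subsection{Almost sure growth}
The following is our main result. Recall that $M(T)$ is defined in \eqref{main}.

\begin{theorem}\label{thm_main}
Let $X$ be $C^r$, $r>0$, or $H^r$, $r>2$, and let $0<\beta<r/3$. There is $\delta>0$, depending on $X$ and $\beta$ only, such that if $\omega_0$ satisfies Hypothesis~\ref{hyp} with this $\delta$, then almost surely,
\[
M(T)\ge T^\beta\qquad\text{for all large enough $T$}.
\]
\end{theorem}

\begin{proof}
Set $C_3=(4r+5)C_2$, and choose $0<\delta\le\delta_0$ with $C_3\delta<\min(1,r-3\beta)$. Fix a realization for which Theorem~\ref{thm_noise} and Proposition~\ref{pr_transfer} hold. In particular, $\omega_0\ne0$. The constants below may depend on the realization but not on $T$. Assume that $T$ is large and $M(T)<T^\beta$. We measure the stretching by the weak $L^2$ norm
\[
B=\sup_{0\le t\le T}\ \sup_{\lambda\ge1}\ \lambda\,\big|\{a\in\T^2;\ |D\Phi_t(a)|\ge\lambda\}\big|^{1/2}.
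\]
Then $1\le B<\infty$, and $\|D\Phi_t\|_{L^1}\le2B$ for $t\le T$.

\smallskip\noindent
\textit{Step 1: Most points are regular.} Let $G_\Lambda$ be the set of the points which are $\Lambda$-regular on $[0,T]$. By \eqref{ubounds}, $|D\Phi_t(a)|$ changes by a factor of at most $2$ over time intervals of length $cT^{-\beta}$. So if it exceeds $\Lambda$ somewhere in $[0,T]$, it exceeds $\Lambda/2$ at one of $CT^{1+\beta}$ fixed times. The set of such $a$ has measure at most $CT^{1+\beta}B^2/\Lambda^2$.

By Lemma~\ref{lem_N} and the conservation of area, the function $a\mapsto\int_0^TN(t,\Phi_t(a))\dd t$ has $L^2$ norm at most $CT^{1+\beta}$. Applying Chebyshev's inequality to it, we get
\begin{equation}\label{bad}
|\T^2\setminus G_\Lambda|\le\big(T^{r+1}B/\Lambda\big)^2,\qquad\Lambda\ge2 .
\end{equation}

\smallskip\noindent
\textit{Step 2: The stretching is large.} Take $\Lambda=T^{r+2}B$, so that $|\T^2\setminus G_\Lambda|\le T^{-2}$. By \eqref{lyap2} and Lemma~\ref{lem_wind}, we have $T/B^2\le CB\log(TB)$. Hence
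\begin{equation}\label{B}
B\ge c\,(T/\log T)^{1/3}.
\end{equation}

\smallskip\noindent
\textit{Step 3: The vorticity detects it.} Choose $t\le T$ and $\lambda\ge1$ so that $A_0=\{|D\Phi_t|\ge\lambda\}$ satisfies $\lambda|A_0|^{1/2}\ge B/2$. Then $\lambda\ge B/2$, and $T\le\lambda^4$ by \eqref{B}. This time, take $\Lambda=4T^{r+1}\lambda\le\lambda^{4r+5}$. By \eqref{bad}, $|\T^2\setminus G_\Lambda|\le|A_0|/4$. Thus $A=A_0\cap G_\Lambda$ has measure at least $B^2/(8\lambda^2)$, and Proposition~\ref{pr_transfer} yields
\[
M(T)\ge c\,\lambda^{r-C_3\delta-2\kappa}B^{2\kappa}\ge c\,B^{r-C_3\delta}.
\]
We used the fact that the exponent of $\lambda$ is positive for both types of spaces. Since $r-C_3\delta>3\beta$, this and \eqref{B} contradict $M(T)<T^\beta$ when $T$ is large.
\end{proof}

\subsection{Almost every initial vorticity}
The translation invariant notion of ``almost every'' in a Banach space is prevalence \cite{HSY}. A Borel set $E\subset X$ is \emph{prevalent} if there is a random element $W$ of $X$, with a compactly supported law, such that $\mathbb P(f+W\in E)=1$ for every $f\in X$. In finite dimensions, this means full Lebesgue measure.

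\begin{corollary}\label{cor_Y}
The set of the $\omega_0\in X$ for which \eqref{main} holds is prevalent and dense. The set of those for which it holds with $\limsup$ in place of $\liminf$ is also a dense $G_\delta$.
\end{corollary}

\begin{proof}
Take random signs and $W=\eps\sum_jj^{-2}2^{-jr}W_j$, with any $\eps>0$. By \eqref{Wj}, the series converges in $X$, uniformly in the signs. So the law of $W$ has compact support, and $\|W\|_X\le C\eps$. Hypothesis~\ref{hyp} holds for $f+W$ with every $\delta\in(0,\delta_0]$, and Theorem~\ref{thm_main} gives \eqref{main} almost surely.

Since $M$ is monotone, we can restrict $T$ to the integers in \eqref{main}. Since $M(T)$ is lower semicontinuous in $\omega_0$, the first set is Borel and the second one is a $G_\delta$.
\end{proof}

\subsection{Gaussian data}
Let $\mathcal W$ be Gaussian white noise on $\T^2$ with its spatial mean removed. The field $(-\Delta)^{-(\sigma+1)/2}\mathcal W$ is a standard model of random data, and it belongs to $X$ almost surely when $\sigma>r$. The invariance of Gaussian measures under \eqref{euler} is studied in \cite{BL}.

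\begin{corollary}\label{cor_G}
Let $X$, $\beta$ and $\delta$ be as in Theorem~\ref{thm_main}, and let $\omega_0=(-\Delta)^{-(\sigma+1)/2}\mathcal W$ with $r<\sigma\le r+\delta$. Then almost surely, $M(T)\ge T^\beta$ for all large enough $T$.
\end{corollary}

\begin{proof}
Let $J\bm w=\sum_j2^{-j\sigma}W_j$. The supports of the terms of $W_j$ have bounded overlap, hence
\[
\|2^{-j\sigma}W_j\|_{H^l}\le C_l2^{j(l-\sigma-1)}\|\bm w_{j,\cdot}\|_{\ell^2},\qquad l=0,1,2,\dots
\]
Use this with $l=0$ and with some $l>\sigma+1$. It shows that the $i$-th Littlewood--Paley piece of $2^{-j\sigma}W_j$ has $H^{\sigma+1}$ norm at most $C2^{-c|i-j|}\|\bm w_{j,\cdot}\|_{\ell^2}$. Thus $J:\ell^2\to H^{\sigma+1}$ is bounded.

By duality, for Gaussian $\bm w$ and small $\eps>0$, the covariance of $\eps J\bm w$ is dominated by $(-\Delta)^{-\sigma-1}$. So $\omega_0$ has the same law as $f+\eps J\bm w$, with $f$ Gaussian and independent of $\bm w$. Almost surely, $\max_k|\bm w_{j,k}|=O(j)$. Then the series $J\bm w$ converges in $X$ by \eqref{Wj}, and hence $f\in X$ as well. We apply Theorem~\ref{thm_main} conditionally on $f$.
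\end{proof}

\begin{remark}\

(a) For $X=C^1$, Corollary~\ref{cor_Y} says that for almost every $\omega_0\in C^1$, the vorticity gradient reaches the size $T^{1/3-o(1)}$ by time $T$. In particular, every steady flow with $C^1$ vorticity has arbitrarily small perturbations with this property.

(b) The norm which grows is that of the data, or a slightly weaker one. We do not prove that the gradient grows for typical $C^\infty$ data.

(c) We have no reason to believe that the exponent $1/3$ is optimal. Example~\ref{ex1} shows that the rate in Theorem~\ref{thm_stretch} cannot be better than linear.

(d) The choice of the torus matters in section~\ref{sec_rot}. In a disk, the rigid rotation is a solution with no stretching at all.
\end{remark}

\section{Noise of critical size}\label{sec_open}
In this section, $X=C^r$ with $r=k+\alpha$, where $k\ge0$ is an integer and $0<\alpha<1$. This space contains noise with amplitudes $\eps_j=\eps2^{-jr}$. The roughness of such noise survives small perturbations, and it detects the stretching at every time.

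\begin{theorem}\label{thm_open}
There is an open dense set $\mathcal O\subset X$ such that for every $\omega_0\in\mathcal O$, we have $\|\omega(t)\|_{C^r}\to\infty$ as $t\to\infty$, and
\[
\big|\{t\ge0;\ \|\omega(t)\|_{C^r}\le R\}\big|\le C(\omega_0)R^{3/r}\log R,\qquad R\ge2 .
\]
\end{theorem}

\begin{proof}
\textit{Step 1: An open set.} For a $C^{r+1}$ curve $\gamma$, defined near $0$ and with $|\gamma'(0)|=1$, set
\[
\mathcal R_\gamma(g)=\lim_{\eta\to0}\big[(g\circ\gamma)^{(k)}\big]_{C^\alpha(-\eta,\eta)},\qquad \mathcal R(g)=\inf_\gamma\mathcal R_\gamma(g),
\]
where the brackets denote the H\"older seminorm. By the chain rule, $(g\circ\gamma)^{(k)}$ equals $D^kg(\gamma)[\gamma',\dots,\gamma']$ plus a Lipschitz function. The seminorm of a Lipschitz function on $(-\eta,\eta)$ tends to zero with $\eta$. Hence $\mathcal R_\gamma(g)\le C\|g\|_{C^r}$, with $C$ independent of $\gamma$. Each $\mathcal R_\gamma$ is a seminorm, so $\mathcal R$ is Lipschitz on $X$, and $\mathcal O:=\{\mathcal R>0\}$ is open.

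\smallskip\noindent
\textit{Step 2: Density.} Take random signs and $W=\eps\sum_j2^{-jr}W_j$. By \eqref{Wj}, the series converges in $C^k$, and
\[
|D^kW(x)-D^kW(x')|\le C\eps\sum_j2^{-j\alpha}\min(1,2^j|x-x'|)\le C\eps|x-x'|^\alpha .
\]
So $\|W\|_{C^r}\le C\eps$, and $\omega_0=f+W$ satisfies Hypothesis~\ref{hyp} for any $f\in X$. Fix a realization for which Theorem~\ref{thm_noise} holds.

Let $\gamma$ be any curve as above; we may assume that $\gamma(0)\in[0,1)^2$. For large $j$, the values at $s=4hi$ of its Taylor polynomial of degree $d$ form a $j$-chain. They differ from $\gamma(4hi)$ by $O((j^2h)^\rho)$. Since $\alpha_0\rho>r$, we get
\[
\STD_j\big(\omega_0;(\gamma(4hi))_i\big)\ge\eps h^r/6
\]
for large $j$. On the other hand, $m=k+1$, so the left-hand side is at most $(4h)^r$ times the $C^\alpha$ seminorm of $(\omega_0\circ\gamma)^{(k)}$ on $[0,4(m+1)j^2h]$. Letting $j\to\infty$, we get $\mathcal R_\gamma(\omega_0)\ge4^{-r}\eps/6$. Thus $f+W\in\mathcal O$, and $\mathcal O$ is dense.

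\smallskip\noindent
\textit{Step 3: Growth.} Let $\omega_0\in\mathcal O$ and $t\ge0$. Choose $x$ and a unit vector $e$ with $|D(\Phi_t^{-1})(x)e|=L(t)$. The curve $\gamma(s)=\Phi_t^{-1}(x+se/L(t))$ is admissible in Step~1, and $\omega_0(\gamma(s))=\omega(t,x+se/L(t))$. Therefore,
\[
\|\omega(t)\|_{C^r}\ge c\,\mathcal R(\omega_0)\,L(t)^r .
\]
Both claims now follow from Theorem~\ref{thm_stretch}.
\end{proof}

\end{document}
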